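\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\fB{\mathfrak B}
\newcommand\tP{\widetilde{\mathcal P}}
\newcommand\tX{\widetilde X}
\newcommand\VW{\mathsf{VW}}
\newcommand\DT{\mathsf{DT}}
\newcommand\NL{\mathsf{NL}}
\newcommand\vir{\mathrm{vir}}
\newcommand\vd{\mathrm{vd}}
\newcommand\tors{\mathrm{tors}}
\newcommand\ch{\operatorname{ch}}
\newcommand\rk{\operatorname{rank}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\codim{\operatorname{codim}}
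\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\title[S-duality for Higgs sheaves and Fano threefolds]{S-duality for twisted Vafa-Witten invariants and for Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vafa-Witten invariants count Higgs sheaves on a surface $S$ whose Higgs field takes values in $K_S$. We replace $K_S$ by a more positive line bundle and prove S-duality for the resulting invariants, on every smooth projective surface and in every rank. We also prove modularity of the Donaldson-Thomas invariants of 2-dimensional sheaves on anticanonically embedded Fano threefolds, in every ample basepoint free class.

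Both results come from an abelianisation formula. A support theorem for virtual cycles shows that the invariants are Noether-Lefschetz numbers, dressed by a power of $\eta$. We prove that these numbers are modular, although the family of surfaces has arbitrarily singular members.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent\textbf{S-duality.}
The Vafa-Witten invariants of a projective surface $S$ \cite{TT1,TT2,Th} count Higgs pairs $(E,\phi\colon E\to E\otimes K_S)$, or equivalently 2-dimensional sheaves on the threefold $K_S$. Their generating series are expected to be modular \cite{VW}. The same is expected for 2-dimensional sheaves on compact threefolds \cite{MSW,GSY,GS1}.

Most known cases rest on computing the series and then recognising it. This is how K3 surfaces are treated in \cite{TT2,Th}, and how the rank 2 monopole branch is treated in \cite{AKL}. Here we look for a geometric reason for modularity which works in all ranks at once.\medskip

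\noindent\textbf{Twisting.}
On a curve, the Hitchin fibration becomes simpler when the canonical bundle is replaced by a more positive line bundle: its cohomology is then controlled by integral spectral curves \cite{Ng,CL,MS}. We prove a counterpart for virtual cycles on surfaces.

Fix an ample, globally generated line bundle $L$ on $S$ such that $L\otimes K_S^{-1}$ is very ample. Let $\VW^L_{r,c_1,c_2}\in\Q$ be the $\C^*$-localised virtual count of semistable trace-free pairs $(E,\phi\colon E\to E\otimes L)$ with fixed determinant; see Definition \ref{def}. We allow strictly semistable pairs. We also allow any $c_1\in H^2(S,\Z)/\tors$, using Brauer-twisted sheaves as in \cite{JK} when $c_1$ is not algebraic. Put
$$
\beta:=c_1+\tbinom r2L,\qquad \Delta:=2rc_2-(r-1)c_1^2,
$$
and
$$
Z_\beta(\tau):=\sum_{c_2}\VW^L_{r,c_1,c_2}\,q^{\frac\Delta{2r}-\frac r{24}c_2(T_S\otimes L)},\qquad q=e^{2\pi i\tau}.
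$$

\begin{thmA}
Let $S$ be any smooth connected projective surface and let $r\ge2$. The series $Z_\beta$ converges on the upper half plane. It is independent of the polarisation and depends only on $\beta$ mod $r$. Moreover
$$
Z_\beta(-1/\tau)=(-1)^N\,r^{-\frac{b_2(S)}2}(-i\tau)^{w}\sum_{\beta'\bmod r}e^{-2\pi i\beta\cdot\beta'/r}\,Z_{\beta'}(\tau),
$$
where $w=-\frac12\big(e(S)+r^2L\cdot(L-K_S)\big)$ and $N=\sum_{i=1}^{r-1}h^0(K_S\otimes L^i)$.
\end{thmA}

The left side is an $SU(r)$ partition function and the sum on the right is an $SU(r)/\Z_r$ partition function. Physically this is the $\mathcal N=2^*$ theory, whose S-duality was worked out for $r=2$ by Manschot-Moore \cite{MM}. Formally setting $L=K_S$ gives the weight $-e(S)/2$ of \cite{VW}. There is no hypothesis on $p_g(S)$ or $b_1(S)$, and there is no holomorphic anomaly even when $p_g(S)=0$.\medskip

\noindent\textbf{Fano threefolds.}
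Let $Y$ be a smooth projective threefold with $K_Y^{-1}$ very ample, and let $D$ be an ample, globally generated line bundle. Semistable 2-dimensional sheaves of class $D$ have virtual dimension $\vd=1-\frac12K_YD^2$. Let $\DT(\beta,n)$ count those whose support passes through $\vd$ general points. Here $\beta$ and $n$ are the normalisations \eqref{charge} of $\ch_2$ and $\ch_3$. Set $\epsilon:=D^3+c_2(Y)D$.

\begin{thmB}
The series $Z_\beta=\sum_n\DT(\beta,n)\,q^{n-\epsilon/24}$ are independent of the polarisation. They form a weakly holomorphic vector-valued modular form of weight $-\vd-\frac12b_2(Y)$, with transformation law \eqref{law}.
\end{thmB}

This applies, for instance, to surfaces of every degree in $\PP^3$.\medskip

\noindent\textbf{Abelianisation.}
In both settings the supports of the sheaves move in a linear system. Its general member $X$ is smooth, and there the sheaves have rank one. Other members are reducible or nonreduced and carry sheaves of higher rank. In Theorem A the entire $\C^*$-fixed locus lies over the most degenerate member of all.

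Nevertheless the smooth members determine the answer. In Section \ref{NLsec} we use their periods to define a Noether-Lefschetz series $\Theta_\beta$.

\begin{thmC}
In both settings $Z_\beta=\kappa\,\eta^{-\epsilon}\,\Theta_\beta$, with the explicit constants $\kappa,\epsilon$ of \eqref{constants}. The $\Theta_\beta$ form a holomorphic modular form for the Weil representation of the vanishing lattice of $X$.
\end{thmC}

Theorems A and B follow. We also obtain a Cardy formula for the invariants, and show that in rank 2 finitely many monopole contributions determine the whole series once $L$ is large.\medskip

\noindent\textbf{Method.}
Let $\delta$ be the geometric genus that a singular member of the linear system loses on resolution. We prove that this loss occurs in codimension \emph{strictly greater} than $\delta$, and we use that inequality twice.

First we let the sheaves be twisted by an arbitrary small class in $H^2(\cO_X)$. This spreads the virtual cycle out to a cycle of larger dimension. Singular surfaces carry too few twisted sheaves to support a component of it.

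Second, we attach to each surface the cohomology of a theta line bundle on $\mathsf E\otimes H^2(X,\Z)$, where $\mathsf E$ is an elliptic curve. These groups form a coefficient system on the linear system, and the periods define a homology class in it over the Tate curve. The inequality shows that this class is determined at one smooth member. There it is made from classical theta functions.\medskip

\noindent\textbf{Earlier work.}
That Noether-Lefschetz theory should explain S-duality is a suggestion of Maulik, developed conjecturally in \cite{FT}. Gholampour-Sheshmani use Noether-Lefschetz theory for sheaves on the fibres of K3 fibrations \cite{GS1}, building on \cite{MP}. They also found the Carlsson-Okounkov factor $\eta^{-\epsilon}$ for certain linear systems on threefolds \cite{GS2}. Sheshmani \cite{Sh} has recently announced modularity for the hyperplane class of the quintic threefold, where all supports are integral.

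Modularity of Noether-Lefschetz classes in smooth families is due to Kudla-Millson \cite{KM} and Garc\'ia \cite{Ga1}. Degenerations with $p_g=1$ are treated in \cite{Ga2,EGT}. We extend the Noether-Lefschetz loci across the discriminant by a theorem of Schnell \cite{Sc}. Our inequality is modelled on the one for curves \cite{DH,Ng}. The use of gerbes to absorb obstructions appears in \cite{Pr}, and theta bundles built from the intersection form of a 4-manifold appear in \cite{GKMP}.\medskip

\noindent\textbf{What is not proved.}
Our results are numerical; we do not treat the $K$-theoretic refinement of \cite{Th}. Nor do they cover $L=K_S$ or compact Calabi-Yau threefolds. There the inequality is no longer strict along reducible surfaces, and in general only mock modularity is expected \cite{ABMP}.

\section{Virtual cycles}

\subsection{Two geometries}
We treat the following cases together. Each consists of a threefold $Y$, a line bundle $D$, and a family of divisors $X_b\subset Y$ parameterised by a $\C^*$-space $\fB$.
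\begin{itemize}
\item[(H)] $\rho\colon Y\to S$ is the total space of $L$, with tautological section $y$, and $D=\rho^*L^r$. The space $\fB=\bigoplus_{i=2}^rH^0(L^i)$ has weights $i$, and $X_b=\{y^r+\sum b_iy^{r-i}=0\}$.
\item[(F)] $Y$ and $D$ are as in Theorem B, and $\fB=H^0(D)\setminus\{0\}$ has weight 1.
\end{itemize}
Put $A:=K_Y^{-1}$. In case (H) this is the pullback of $L\otimes K_S^{-1}$.

Let $X$ be a smooth member. By the Lefschetz theorem $H_i(Y,X;\Z)=0$ for $i\le2$. (In case (H), deform $X$ to a cyclic cover. Then $S$ is built from the branch curve by attaching cells of dimension $\ge2$, and these lift to $X$.) Therefore
$$
\Lambda:=H^2(Y,\Z)/\tors\ \subset\ H^2(X,\Z)/\tors
$$
is a primitive nondegenerate sublattice. Its orthogonal complement $V$ is the \emph{vanishing lattice}. It is even, because $K_X\in\Lambda$. It has $2N$ positive directions, where
$$
N:=p_g(X)-p_g(S)\ \text{ in case (H)},\qquad N:=p_g(X)\ \text{ in case (F)}.
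$$
Given $\beta\in\Lambda^\vee$, the integral classes on $X$ which restrict to $\beta$ on $\Lambda$ project to a coset $\mu(\beta)\in V^\vee/V$. This gives an isomorphism $\Lambda^\vee/\Lambda\cong V^\vee/V$ which reverses the sign of the $\Q/\Z$-valued pairings. We set
\begin{equation}\label{constants}
\epsilon:=e(X)+\int_XDA,\qquad
\kappa:=\begin{cases}\kappa_0\prod_{i=2}^ri^{-h^0(L^i)}&\text{(H)}\\ \kappa_0&\text{(F)}\end{cases}
\end{equation}
where $\kappa_0:=r^{b_1(S)}|H^2(S,\Z)_{\tors}|$ in case (H) and $\kappa_0:=1$ in case (F).

The \emph{charge} $(\beta,n)$ of a compactly supported 2-dimensional sheaf $\cE$ of class $[X]$ is
\begin{equation}\label{charge}
\beta:=\ch_2(\cE)+\tfrac12D\cdot[X]\in\Lambda^\vee,\quad
n:=\tfrac12\beta^2-\tfrac12\beta(D)+\tfrac16\!\int_X\!D^2-\ch_3(\cE).
\end{equation}
Suppose $\cE=I\otimes M$, where $M$ is a line bundle on $X$ and $I\subset\cO_X$ has colength $k$. Then $\beta=c_1(M)|_\Lambda$ and
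\begin{equation}\label{nk}
n=k-\tfrac12m^2,
\end{equation}
where $m\in\mu(\beta)$ is the projection of $c_1(M)$ to $V^\vee$.

In case (H) the sheaf $\cE$ is equivalent to a Higgs pair with $E=\rho_*\cE$. Here $\Lambda^\vee=H^2(S,\Z)/\tors$ with $\frac1r$ times the intersection form, and $\Lambda=r\Lambda^\vee$. Riemann-Roch and adjunction give
\begin{equation}\label{dict}
\beta=c_1(E)+\tbinom r2L,\qquad n=\frac\Delta{2r}+\frac{r^3-r}{24}L^2,
\end{equation}
and $\epsilon=r\,c_2(T_S\otimes L)+(r^3-r)L^2$. So the exponent of $q$ in Theorem A is $n-\epsilon/24$. In case (F), adjunction gives $\epsilon=D^3+c_2(Y)D$.

\subsection{Twisted sheaves}
Let $\xi$ be a \v Cech 2-cocycle of holomorphic functions. A \emph{$\xi$-twisted sheaf} is a collection of local coherent sheaves whose gluing maps satisfy the cocycle condition up to $\exp(2\pi i\xi)$. Since $\xi$ is a smooth coboundary, such a sheaf has a topological Chern character. By the exponential sequence, a $\xi$-twisted line bundle with first Chern class $c$ exists if and only if $c^{0,2}=[\xi]$ in $H^2(\cO)$. (This fixes our sign convention.)

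In case (H), sheaves of charge $(\beta,n)$ are understood to be twisted by a cocycle $\xi_0$ on $S$ of class $c_1^{0,2}/r$. This is a torsion Brauer class, so they are algebraic and have the usual theory of Gieseker stability \cite{Yo}. In case (F) we set $\xi_0=0$.

\subsection{Stable case}
Fix a polarisation $\cO(1)$. For semistable $\cE$, positivity of $A$ gives
$$
\Ext^3_Y(\cE,\cE)=\Hom(\cE,\cE\otimes A^{-1})^*=0,
$$
so the standard obstruction theory is perfect. In case (H) we follow \cite{TT1}: we impose $\operatorname{tr}\phi=0$, fix $\det E$, and remove $R\Gamma(\cO_S)\oplus R\Gamma(L)[-1]$ from $R\Hom_Y(\cE,\cE)$. We take one determinant for each integral lift of $c_1$. The virtual dimension is
$$
\vd=\dim\fB-N\ \text{ in case (H)},\qquad \vd=\dim|D|-N\ \text{ in case (F)}.
$$
Suppose semistability implies stability. In case (H) we integrate $1$ over the virtual cycle by $\C^*$-localisation and set the equivariant parameter to 1. In case (F) we integrate $h^{\vd}$, where $h$ is the hyperplane class of $|D|$.

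\subsection{Semistable case}
We rigidify in the manner of Joyce-Song \cite{JS}. We use sections over a curve, because these will still make sense after twisting.

Fix a smooth divisor $\Sigma\subset Y$ which meets every component of every $X_b$ in a curve. In case (F) take a very ample divisor of large degree. In case (H) take the preimage of a smooth ample curve in $S$, and trivialise $\xi_0$ on that curve. For $j\gg0$ put
$$
\Phi(\cE):=H^0\big(\cE(j)|_\Sigma\big).
$$
The equation of $\Sigma$ is a nonzerodivisor on pure sheaves. So $\Phi$ is exact and faithful on the semistable sheaves with our reduced Hilbert polynomial and at most our multiplicity. It defines a vector bundle, of rank $\chi>0$ say, on the moduli stack.

A pair $(\cE,v)$ with $0\ne v\in\Phi(\cE)$ is \emph{stable} if $\cE$ is semistable and $v\notin\Phi(\cF)$ for each $\cF\subsetneq\cE$ with the same reduced Hilbert polynomial. Stable pairs have no automorphisms. They form an algebraic space $\cP$ which is smooth over the stack of semistable sheaves, and so has a virtual cycle.

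\begin{lem}\label{langton}
The support map from $\cP$ to $\fB$ (case (H)) or to $|D|$ (case (F)) is proper.
\end{lem}

\begin{proof}
Take a family over a discrete valuation ring with parameter $t$, whose support extends over $t=0$. Choose a flat extension $\cE$ with pure special fibre $\cE_0$. Langton's algorithm \cite[Theorem 2.B.1]{HL} replaces $\cE$ by the kernel of its map to a destabilising quotient of $\cE_0$. Either it terminates, or it produces a flat destabilising quotient of the $t$-adic completion of $\cE$. So we may assume $\cE_0$ is semistable.

Scale $v$ so that $v_0\ne0$. Let $\cF\subset\cE_0$ be the smallest subsheaf of the same reduced Hilbert polynomial with $v_0\in\Phi(\cF)$. Replace $\cE$ by $\ker(\cE\to\cE_0/\cF)$ and repeat. The special fibre stays semistable, $v$ lifts, and the new $\cF$ surjects onto the old one. If we never reach $\cF=\cE_0$, these surjections are eventually isomorphisms. As in Langton's argument we then get a nontrivial flat quotient of the completion which kills $v$. This contradicts stability of the generic fibre.

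Two stable limits are related by a map which is nonzero at $t=0$ and sends $v$ to $t^av$, with $a\ge0$. If $a>0$ its kernel at $t=0$ destabilises the first limit. So $a=0$, and stability of the second limit makes the map surjective, hence an isomorphism.
\end{proof}

\begin{defn}\label{def}
In cases (H) and (F) respectively,
$$
\VW^L(\beta,n):=\frac1\chi\int_{[\cP]^{\vir}}e(\Phi/v),\qquad
\DT(\beta,n):=\frac1\chi\int_{[\cP]^{\vir}}e(\Phi/v)\,h^{\vd}.
$$
The first integral is defined by localisation, with equivariant parameter 1.
\end{defn}

The Euler class of the rank $\chi-1$ bundle $\Phi/v$ is the insertion used by Joyce \cite{Jo}. When there are no strictly semistable sheaves, $\cP$ is a $\PP^{\chi-1}$-bundle and we recover the previous definition. Independence of $\Sigma$ and $j$ will follow from Theorem \ref{abel}.

\subsection{Reduction to a compact family}
Let $B=\PP^N$. In case (F) embed $B$ in $|D|$ as a general linear subspace, and put $\cY=Y\times B$. In case (H) choose a general section of $\bigoplus_{i=2}^rH^0(L^i)\otimes\cO_B(i)$, and let $\cY$ be the total space of $L\boxtimes\cO_B(1)$.

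Either way we have a map $B\to[\fB/\C^*]$ and a flat family of surfaces
$$
\pi\colon\cX\to B,\qquad\cX\subset\cY.
$$
By Bertini, $\cX$ is smooth and the map is transverse to any given invariant stratification of $\fB$.

Base change gives a proper space $\cP_B$ with a virtual cycle. Define
\begin{equation}\label{J}
J(\beta,n):=\frac1\chi\int_{[\cP_B]^{\vir}}e(\Phi/v).
\end{equation}
In case (F) this is $\DT(\beta,n)$. In case (H), push $\frac1\chi e(\Phi/v)\cap[\cP]^{\vir}$ forward to $\fB$. The result is an equivariant class of codimension $N$, so it is a multiple of the $N$th power of the equivariant parameter. Pulling back to $B$ shows that the multiple is $J(\beta,n)$. Localising to $0\in\fB$ then gives
\begin{equation}\label{VWJ}
\VW^L(\beta,n)=J(\beta,n)\prod_{i=2}^ri^{-h^0(L^i)}.
\end{equation}

\section{A Severi inequality}

For $b\in\fB$ let $\tX_b$ be the minimal resolution of the normalisation of $(X_b)_{\mathrm{red}}$. It may be disconnected. Define the constructible function
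$$
\delta(b):=h^2(\cO_{X_b})-h^2(\cO_{\tX_b}).
$$
The map $H^2(\cO_{X_b})\to H^2(\cO_{\tX_b})$ is dual to the injective trace map on 2-forms. So it is onto, with kernel of dimension $\delta(b)$.

\begin{prop}\label{severi}
Let $Z\subset\fB$ be an irreducible subvariety whose general member is singular, with invariant $\delta$. Then $\codim Z>\delta$.
\end{prop}

\begin{proof}
In case (H), translating $y$ identifies $\bigoplus_{i=1}^rH^0(L^i)$ with $\fB\times H^0(L)$, so we may work with this larger space. Let $\mathfrak t\subset H^0(Y,D)$ be its tangent space, and let
$$
\mathfrak k:=\bigoplus_{i=0}^{r-1}H^0(K_S\otimes L^i)\,y^{r-1-i}\ \subset\ H^0(Y,K_Y\otimes D).
$$
We regard sheaves on $X_b$ as sheaves on $S$, and write $H^0(A)$ for $H^0(S,L\otimes K_S^{-1})$. In case (F) put $\mathfrak t=H^0(D)$ and $\mathfrak k=H^0(K_Y\otimes D)$. In both cases
\begin{itemize}
\item the residue identifies $\mathfrak k$ with $H^0(\omega_{X_b})$ for every $b$,
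\item $H^0(A)\cdot\mathfrak k\subset\mathfrak t$, and
\item $\mathfrak t$ generates $\cO_{X_b}(D)$, as a sheaf on $S$ or on $Y$ respectively.
\end{itemize}

Let $X$ be a general member of $Z$, with resolution $f\colon\tX\to X$. Write its local equation as $s=\prod s_i^{r_i}=s's_{\mathrm{red}}$. Define ideals in $\cO_Y$ by
\begin{align*}
\mathfrak a&:=s'\cdot\big\{g:\ g\operatorname{Res}(dx_1dx_2dx_3/s_{\mathrm{red}})\text{ is regular on }\tX\big\},\\
\mathfrak j&:=s'\cdot\big\{g:\ f^*g\in(\partial_1s_{\mathrm{red}},\partial_2s_{\mathrm{red}},\partial_3s_{\mathrm{red}})\cO_{\tX}\big\}.
\end{align*}
Multiplying the residue by $\partial_1s_{\mathrm{red}}$ gives $dx_2dx_3$, and similarly for the other derivatives. Hence $(s)\subset\mathfrak j\subset\mathfrak a$.

Near a general point of $Z$ the maps $f$ fit into a family, after an \'etale base change. A tangent vector $\dot s$ to $Z$ therefore comes with local sections $\dot f$ of $f^*T_Y$, such that $\dot s_i=-ds_i(\dot f)$ on the $i$th component of $\tX$. Now $\dot s=s'\sum_ir_i\dot s_i\prod_{l\ne i}s_l$, and on the $i$th component the sum equals $-r_i\,ds_{\mathrm{red}}(\dot f)$. So $\dot s\in\mathfrak j$.

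Put $Q=\cO_Y/\mathfrak j$. Let $I$ and $I'$ be the images of $\mathfrak k$ in $H^0(Q\otimes K_Y\otimes D)$ and of $\mathfrak t$ in $H^0(Q\otimes D)$. We have just shown that $\codim Z\ge\dim I'$. The elements of $\mathfrak k$ which lie in $\mathfrak a$ inject into $H^0(K_{\tX})$. So the image of $\mathfrak k$ modulo $\mathfrak a$ has dimension $\ge\delta$, and hence $\dim I\ge\delta$.

Suppose that $\dim I'\le\delta$. Choose $a\in H^0(A)$ which vanishes at no associated point of $Q$. Then the inclusions
$$
aI\ \subset\ H^0(A)\cdot I\ \subset\ I'
$$
are equalities of spaces of dimension $\delta$. Thus $I'$ is preserved by the functions $a'/a$ for $a'\in H^0(A)$. By very ampleness these generate the coordinate ring of the affine set $\{a\ne0\}$. Since $I'$ generates $Q\otimes D$, it is the whole module of sections over this set. So $Q$ has finite length $\delta$.

The quotient $\cO_Y/\mathfrak a$ has length $\ge\delta$, so $\mathfrak j=\mathfrak a$. Since $\mathfrak j$ has finite colength, $X$ is reduced with isolated singularities, and hence is normal.

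Let $C$ be the fundamental cycle over a singular point of $X$. Coordinates centred at that point vanish along $C$, so the forms $dx_idx_j$ vanish along $C$ too. Thus $\mathfrak j=\mathfrak a$ implies $f_*K_{\tX}(-C)=f_*K_{\tX}$. On the other hand $-C$ is $f$-nef, so $R^1f_*K_{\tX}(-C)=0$. The quotient of these two sheaves is therefore $H^0(K_{\tX}|_C)$, whose dimension is at least
$$
\chi(K_{\tX}|_C)=\tfrac12\big(K_{\tX}\cdot C-C^2\big).
$$
This is positive because the resolution is minimal, a contradiction.
\end{proof}

Let $U\subset B$ be the locus of smooth fibres. By transversality, $B\setminus U$ is a union of strata $Z$ on which $\delta$ is constant and
\begin{equation}\label{strict}
\dim Z\ <\ N-\delta.
\end{equation}

\section{Noether-Lefschetz cycles}\label{NLsec}

The sheaf $G:=R^2\pi_*\cO_{\cX}$ is locally free and commutes with base change. Put $F:=G/H^2(\cO_S)$ in case (H) and $F:=G$ in case (F). This has rank $N$, and is respectively
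$$
\bigoplus_{i=1}^{r-1}H^2(L^{-i})\otimes\cO_B(-i)\qquad\text{or}\qquad H^3(D^{-1})\otimes\cO_B(-1).
$$
In particular
\begin{equation}\label{sign}
(-1)^N\int_Bc_N(F)>0.
\end{equation}

The vanishing lattices $V_b$ form a polarised variation of Hodge structure over $U$. Monodromy fixes $\Lambda$, so it preserves each coset $\mu(\beta)$. Consider the covering space
$$
\Gamma^\circ_{\beta,n}:=\big\{(b,m):\ b\in U,\ m\in\mu(\beta)\subset V_b^\vee,\ -\tfrac12m^2=n\big\}
$$
of $U$. It maps to the total space of $F$ by $m\mapsto m^{0,2}$.

We use the main theorem of \cite{Sc}. Take a polarised integral variation of weight zero on a Zariski open subset of a complex manifold, and let $\mathcal M$ be its extension as a Hodge module. The theorem concerns the map from integral classes of bounded self-intersection to $\operatorname{Spec}\operatorname{Sym}F_{-1}\mathcal M$. It says that this extends to a finite holomorphic map on a normal analytic space, in which the original classes are dense and open.

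Since $\cX$ is smooth, the lowest Hodge piece of the extension of $R^2\pi_*\Q|_U$ is $\pi_*\omega_{\cX/B}=G^*$, by \cite{Sa}. Splitting off the constant summand $\Lambda$ gives $F_{-1}\mathcal M=F^*$ for the Tate twist of $V^\vee$. So we obtain finite maps
$$
\Gamma_{\beta,n}\longrightarrow F
$$
from normal $N$-dimensional spaces $\Gamma_{\beta,n}\supset\Gamma^\circ_{\beta,n}$. We intersect them with the compact zero section.

\begin{defn}
$\NL(\beta,n):=[\Gamma_{\beta,n}]\cdot[0_F]$ and $\Theta_\beta:=\sum_n\NL(\beta,n)\,q^n$.
\end{defn}

Fix a smooth Hermitian norm $|\cdot|$ on $F$, and let $\|\cdot\|$ be the Hodge norm over $U$.

\begin{lem}\label{norm}
There is a constant $C$ such that $\|m\|^2\le-m^2+C|m^{0,2}|^2$ for all $b\in U$ and $m\in V_b\otimes\R$.
\end{lem}

\begin{proof}
The class $m$ is primitive, so $\|m\|^2=-m^2+4\|m^{0,2}\|^2$. In case (H), $m^{0,2}$ is orthogonal to $H^2(\cO_S)$, so it is the shortest lift to $G$ of its image in $F$. It therefore suffices to bound the Hodge norms of a local frame of $G$ near any point of $B$. Represent the frame by smooth $\overline\partial$-closed $(0,2)$-forms on $\cX$. Their $L^2$ norms on the fibres are bounded, because the fibres have constant volume. Harmonic representatives have no larger norm.
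\end{proof}

\begin{lem}\label{constant}
If $n\le0$ then $\NL(\beta,n)=0$, except that $\NL(\beta,0)=\int_Bc_N(F)$ for $\beta\in\Lambda$.
\end{lem}

\begin{proof}
By Lemma \ref{norm}, $\Gamma_{\beta,n}$ misses the zero section when $n<0$. Suppose that a component with $m^2=0$ and $m\ne0$ meets the zero section. The multiples of $m$ then give infinitely many components through the same point of $F$, contradicting finiteness. This leaves $m=0$, which gives the zero section itself.
\end{proof}

\section{Abelianisation}

Define integers $a_k$ by $\sum a_kq^k=\prod_{j\ge1}(1-q^j)^{-\epsilon}$. Carlsson-Okounkov \cite[Corollary 1]{CO} show that, for smooth $X$,
\begin{equation}\label{CO}
\int_{X^{[k]}}c_{2k}\big(R\Gamma(\cO_X(D))-R\Hom_X(I,I\otimes D)\big)=a_k.
\end{equation}
Indeed their exponent is $e(X)+D\cdot(D-K_X)$, which equals $\epsilon$ by adjunction.

\begin{thm}\label{abel}
$J(\beta,n)=\kappa_0\sum_{k\ge0}a_k\,\NL(\beta,n-k)$.
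\end{thm}

The proof takes up this section. We realise the left side as the intersection of $0_F$ with a cycle in $F$, and then identify that cycle.

\subsection{A universal gerbe}
Choose an affine space bundle $B'\to B$ with affine total space. A prime will denote pullback to $B'$. Pullback is an isomorphism on Borel-Moore homology, so it loses no information.

Since $B'$ is Stein, $H^2(\cX',\pi^*G^*)=H^0(B',G\otimes G^*)$. We claim that the identity element extends to an open neighbourhood $\mathcal N$ of $\cX'$ in $\cY'$.

In case (H) it extends to all of $\cY'$, because $G=\bigoplus_{i=0}^{r-1}H^2(L^{-i})(-i)\,y^i$. We represent the summand $i=0$ by cocycles pulled back from $S$.

In case (F), choose a smooth function on $Y\times B'$ whose Laplacian along $Y$ is positive at the points of $\cX'$. This is possible locally on $B'$ because $X_b\ne Y$, and we patch with a partition of unity on $B'$. Add a sufficiently convex plurisubharmonic exhaustion of $B'$. The Levi form of the sum has at most two nonpositive eigenvalues along $\cX'$, so $\cX'$ is strongly 3-complete. By \cite[Theorem 1]{De}, a strongly 3-complete subvariety has a strongly 3-complete neighbourhood $\mathcal N$. Then $H^3(\mathcal N,G^*(-\cX'))=0$ by the Andreotti-Grauert theorem, which proves the claim.

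Choose a cocycle representing the extension. For each $(b,\xi)$ in the total space $G'$ this gives a cocycle near $X_b\subset\cY_b$. It is holomorphic in $b$, linear in $\xi$, and has class $\xi$ on $X_b$.

On the family of curves $\cX'\cap\Sigma$ it is a coboundary, since $B'$ is Stein. Fix a trivialisation there which is linear in $\xi$, and which in case (H) extends the one chosen for $\xi_0$. Then $\Phi$ is defined for twisted sheaves on $X_b$.

\subsection{Spreading out the virtual cycle}
Consider quadruples $(b,\xi,\cE,v)$, where $\cE$ is a pure $\xi$-twisted sheaf of charge $(\beta,n)$ with support divisor $X_b$, and $0\ne v\in\Phi(\cE)$. We do not fix the determinant.

We use the deformation theory of compactly supported coherent analytic sheaves \cite{ST}, and the resulting moduli spaces of objects without automorphisms \cite{FL}. These are constructed from gluing data on a finite Stein cover of the support. Twisting only multiplies the cocycle equation by a given holomorphic unit, so the construction applies to twisted sheaves too. The tangent and obstruction spaces are again $\Ext^1_Y(\cE,\cE)$ and $\Ext^2_Y(\cE,\cE)$.

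The vanishing of automorphisms, of $\Ext^3_Y(\cE,\cE)$ and of $H^1(\cE(j)|_\Sigma)$ are open conditions. So, near the stable pairs with $\xi=\xi_0$, our quadruples form an analytic space $\tP$ with a perfect obstruction theory relative to $G'$. The relative virtual tangent bundle has class
\begin{equation}\label{Tvir}
\Phi(\cE)-R\Hom_Y(\cE,\cE)-H^0(\cO_{X_b}(D)).
\end{equation}
The last term accounts for the equations which fix the support. We obtain a virtual cycle \cite{BF} in Borel-Moore homology, and a map
$$
p\colon\tP\longrightarrow F'.
$$

In case (F), the fibre of $p$ over the zero section is $\cP'_B$. In case (H), $\xi$ is still free to move in $H^2(\cO_S)$ on this fibre. But $\det\rho_*\cE$ is an $r\xi$-twisted line bundle, which forces $\xi=\xi_0$ scheme theoretically. The freedom in $\xi$ removes $H^2(\cO_S)$ from the obstructions, and the support condition removes $H^0(L)$ from the deformations. So the fibre is $\cP_B'$ with its usual virtual cycle, except that the determinant moves in $\Pic(S)$.

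To fix the determinant we cap with the pullback $\alpha$ of the point class of each component of $\Pic(S)$. It is the product of the slant products of $\ch_2(\cE)$ with a basis of $H^3(S,\Z)/\tors$. It is therefore defined on all of $\tP$. In case (F) put $\alpha=1$.

The uniqueness argument in Lemma \ref{langton} shows that $\tP$ is Hausdorff near $p^{-1}(0)$. Also $p^{-1}(0)$ is proper over $B'$. So after shrinking $\tP$ we may assume that $p$ is proper over an open neighbourhood $\Omega\subset F'$ of the zero section. Put
$$
\gamma:=\tfrac1\chi\,p_*\big(e(\Phi/v)\,\alpha\cap[\tP]^{\vir}\big).
$$
By \eqref{Tvir} this has complex dimension $\dim B'$. It is supported on the analytic set $p(\tP)$. Virtual cycles commute with base change, so
\begin{equation}\label{gamma}
\gamma\cdot[0_{F'}]=J(\beta,n)\,[\text{a fibre of }B'\to B].
\end{equation}

\subsection{Singular surfaces}
Let $\cE$ be a $\xi$-twisted sheaf with support $X_b$. Its pullback to a component of $\tX_b$ has some rank $l>0$. The determinant of the pullback is an $l\xi$-twisted line bundle. Hence the image of $\xi$ in $H^2(\cO_{\tX_b})$ lies in the countable image of $H^2(\tX_b,\Q)$.

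So the fibre of $p(\tP)$ over $b$ lies in countably many affine spaces of dimension $\le\delta(b)$. By \eqref{strict}, the part of $p(\tP)$ over $B\setminus U$ has dimension $<\dim B'$. Therefore $\gamma$ is determined by its restriction over $U$.

\subsection{Smooth surfaces}
Over $b\in U$ we have $\cE=I\otimes M$, where $M$ is a twisted line bundle with $c_1(M)^{0,2}=\xi$. By \eqref{nk}, the space of \emph{all} quadruples over $U$ is a union over $k$ of proper families over $(\Gamma^\circ_{\beta,n-k})'$. The connected components of a fibre correspond to the integral classes $c_1(M)$ with the given projections $\beta$ and $m$. There are $|H^2(Y,\Z)_{\tors}|$ of these.

Over $U$ and $\Omega$, the space $\tP$ is open in this union. It is also closed, because $p$ is proper. So it is a union of connected components.

Each such component is smooth. The components of its fibres are $\PP^{\chi-1}$-bundles over $\Pic^0(X)\times X^{[k]}$. In $K$-theory,
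$$
R\Hom_Y(\cE,\cE)=R\Hom_X(I,I)-R\Hom_X(I,I\otimes D),
$$
and $\cO_X(D)$ has no higher cohomology. So on a fibre \eqref{Tvir} shows that the obstruction bundle has rank $2k$ and the same Chern classes as the class in \eqref{CO}.

The class $e(\Phi/v)$ has degree $\chi$ on $\PP^{\chi-1}$. In case (H), $\alpha$ has degree $r^{b_1(S)}$ on $\Pic^0(X)\cong\Pic^0(S)$, where the norm map is multiplication by $r$. Thus a component of $\Gamma'_{\beta,n-k}|_\Omega$ contributes to $\gamma$ with multiplicity $\kappa_0a_k$, provided that all the quadruples over it belong to $\tP$.

\subsection{No component is missed}
It remains to check this proviso for the components which meet the zero section; the others do not affect \eqref{gamma}. The issue is that such a component may meet the zero section only over singular surfaces.

Choose a small disc $\mathbb D$ mapping to the component, with centre on the zero section and with $\mathbb D^*$ over $U$. Choose one of the integral classes $c\in H^2(X_t,\Z)$ above it. After base change, $c$ is monodromy invariant. We must find a family of twisted pairs over $\mathbb D$, with invariants $(c,k)$ for $t\ne0$, which is stable at $t=0$. It will then lie in $\tP$ for small $t$, and so will its whole connected component.

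The section $\xi(t):=c^{0,2}$ of $G$ extends over $t=0$, with value $\xi_0$. Indeed its image in $F$ extends by zero, and in case (H) its trace to $S$ is constant.

Let $\cW\to\cX_{\mathbb D}$ be a resolution which is an isomorphism over $\mathbb D^*$. Write $W_0$ for its central fibre and $\cW^*$ for the complement. We claim that $c$ extends to $H^2(\cW,\Z)$ after a further base change.

The lifts of $c$ to $H^2(\cW^*,\Z)$ form a torsor under $H^1(X_t,\Z)=H^1(Y,\Z)$. By the local invariant cycle theorem, some rational lift extends to $\cW$. It differs from an integral lift by an element of $H^1(Y,\Q)$, which becomes integral after base change. The obstruction to extending the resulting integral lift is then a torsion element of
$$
H^3(\cW,\cW^*;\Z)\cong H_3(W_0,\Z).
$$
This group is torsion free, because $H_4(W_0,\Q)\to H_4(W_0,\Q/\Z)$ is onto. The claim follows.

Call the extension $\tilde c$. The sheaf $R^2\pi_*\cO_{\cW}$ is torsion free, by Koll\'ar's theorem and duality. So $\tilde c^{0,2}=\xi$ on all of $\cW$, and there is a $\xi$-twisted line bundle of class $\tilde c$ on $\cW$.

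Push it down to $\cX_{\mathbb D}$ and multiply by the ideal of $k$ sections which are disjoint over $\mathbb D^*$. (These exist after base change.) Call the result $\cE$. Now replace $\cE$ by $\cE[t^{-1}]\cap\cE^{**}$. Its central fibre embeds in that of the reflexive sheaf $\cE^{**}$, so is pure.

The central fibre is $\xi_0$-twisted, hence algebraic, so we can run the two algorithms of Lemma \ref{langton}. For the second we take any nonzero section $v$ of $\Phi(\cE)$. Suppose that either fails to terminate. We then get a flat formal quotient of $\cE$ whose support is a nonzero divisor strictly smaller than $\cX_{\mathbb D}$. This divisor is algebraic over $\C[\![t]\!]$, which contradicts the integrality of the generic fibre. So we reach a stable pair, as required.

Thus near the zero section $\gamma=\kappa_0\sum_ka_k[\Gamma'_{\beta,n-k}]$. Together with \eqref{gamma} this proves Theorem \ref{abel}.\qed

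\section{Modularity}

\begin{thm}\label{mod}
The $\Theta_\beta$, for $\beta\in\Lambda^\vee/\Lambda$, form a holomorphic modular form of weight $k=\frac12\rk V$ for the Weil representation of $V(-1)$. That is, $\Theta_\beta(\tau+1)=e^{-\pi i\mu(\beta)^2}\Theta_\beta(\tau)$ and
\begin{equation}\label{law}
\Theta_\beta(-1/\tau)=\frac{(-1)^N(-i\tau)^k}{\sqrt{|\Lambda^\vee/\Lambda|}}\sum_{\beta'}e^{-2\pi i\beta\cdot\beta'}\,\Theta_{\beta'}(\tau).
\end{equation}
\end{thm}

\subsection{Theta bundles}
Let $W$ be an even lattice, possibly degenerate. Let $\mathsf E$ be the universal elliptic curve over the moduli stack $\mathcal M_{1,1}$. The quadratic form $-u^2/2$ determines a symmetric line bundle $\cL$ on the abelian scheme $\mathsf E\otimes W$, trivialised at the origin. It is a tensor product of pullbacks of the Poincar\'e bundle, and is functorial for maps of lattices which preserve the forms.

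Let $\Theta(W)$ be the derived pushforward of $\cL$ to $\mathcal M_{1,1}$. It is contravariant in $W$, and $\Theta(0)=\cO$. Mumford's index theorem \cite[Section 16]{Mu}, with the K\"unneth formula for the radical of $W$, gives
\begin{equation}\label{index}
H^j(\Theta(W))=0\quad\text{for }j<b_+(W).
\end{equation}
If $W$ is nondegenerate, $\Theta(W)$ is a vector bundle in degree $b_+(W)$.

Over the Tate curve this complex is explicit. Let $K=\C(\!(q^{1/d})\!)$ with $d$ sufficiently divisible. Then $\mathsf E\otimes W$ is the quotient of the rigid analytic torus $\mathbb G_m\otimes W$ by $q^W$. The torus has no higher coherent cohomology, and $\cL$ is trivial on it. Its ring of functions is
$$
R_W=\Big\{\sum_{\lambda\in\Hom(W,\Z)}f_\lambda z^\lambda:\ f_\lambda\in K,\ \operatorname{ord}_q(f_\lambda)/|\lambda|\to\infty\Big\}.
$$
By GAGA and Cartan-Leray, $\Theta(W)\otimes K$ is the complex of group cochains of $W$ with values in $R_W$, functorially in $W$. The action is
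\begin{equation}\label{action}
u\cdot z^\lambda=q^{-\lambda(u)-u^2/2}\,z^{\lambda+(u,\,\cdot\,)}.
\end{equation}

Now take $W=V$. Let $\varpi\colon V_\R\to\R^{2N}$ be a surjection with negative definite kernel. Let $\Psi$ be a compactly supported top form on $\R^{2N}$ of integral 1. For $\mu\in V^\vee/V$ define a homogeneous $2N$-cocycle by
\begin{equation}\label{theta}
\vartheta_\mu(u_0,\ldots,u_{2N}):=\sum_{m\in\mu}q^{-m^2/2}z^m\int_{t\in\Delta^{2N}}\Big(\varpi\big(m-\textstyle\sum t_iu_i\big)\Big)^*\Psi.
\end{equation}
The sum converges because $\varpi(m)$ is bounded in the nonzero terms. By Stokes' theorem its class is unchanged when we vary $\Psi$ or deform $\varpi$.

\begin{lem}\label{classical}
The classes $\vartheta_{\mu(\beta)}$ are the $q$-expansions of a weakly holomorphic modular form with values in the bundle $H^{2N}(\Theta(V))$. It has the transformation law of Theorem \ref{mod}.
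\end{lem}

\begin{proof}
Choose an orthogonal sum $V_+\oplus V_-\subset V$ of finite index, with $V_+$ positive and $V_-$ negative definite. Deform $\varpi$ to the projection onto $V_+\otimes\R$. Pullback along the isogeny $\mathsf E\otimes(V_+\oplus V_-)\to\mathsf E\otimes V$ is split injective on cohomology. It takes $\vartheta_\mu$ to the sum of the products $\vartheta_{\mu_+}\vartheta_{\mu_-}$ over the cosets $(\mu_+,\mu_-)\subset\mu$. This summation intertwines the Weil representations, so it is enough to treat definite lattices.

For $V_-$, formula \eqref{theta} is the classical theta function, of weight $\frac12\rk V_-$.

For $V_+$, evaluation on the fundamental cycle of the torus $V_{+,\R}/V_+$ identifies top group cohomology with coinvariants. It takes $\vartheta_\mu$ to the class of $q^{-m^2/2}z^m$, for any $m\in\mu$. A basis of $H^0(\cL^{-1})$ is given by the classical theta functions
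$$
\theta_\nu=\sum_{m\in\nu}q^{m^2/2}z^{-m}.
$$
Trivialise the canonical bundle by $\prod dz_i/z_i$. Then Serre duality is, up to an overall sign, the constant term of the product. So the $\vartheta_\mu$ form the basis dual to the $\theta_\nu\prod dz_i/z_i$.

The latter have weight $N-2N$. Hence the $\vartheta_\mu$ have weight $N$ and transform in the dual representation. The sign in \eqref{law} comes from $\tau^{2N}(-i\tau)^{-N}=(-1)^N(-i\tau)^N$.
\end{proof}

\subsection{Chains with theta coefficients}
Triangulate $B$ compatibly with the strata of \eqref{strict}, so that $R^2\pi_*\Z$ is constant on open simplices. For $b$ in an open simplex $\sigma$ put
$$
V_\sigma:=\Lambda^\perp\subset H^2(X_b,\Z)/\tors.
$$
The form is the cup product evaluated on the cycle $[X_b]$, with its multiplicities. Classes in $V_\sigma$ extend over the open star of $\sigma$. So there are maps $V_\sigma\to V_{\sigma'}$, preserving the forms, whenever $\sigma$ is a face of $\sigma'$. In particular $V_\sigma$ is even.

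The cokernel of $H^2(X_b,\R)\to H^2(\tX_b,\R)$ embeds in $H^2$ of a curve, so it has type $(1,1)$. Hence all real classes of type $(2,0)+(0,2)$ on $\tX_b$ lift to $X_b$. The form is positive definite on them. Orthogonality to $\Lambda$ imposes at most $2p_g(S)$ conditions on them in case (H), and none in case (F). Thus $b_+(V_\sigma)\ge2(N-\delta)$, and \eqref{strict} gives
\begin{equation}\label{gap}
b_+(V_\sigma)\ \ge\ \dim_\R\sigma+2\qquad\text{for }\sigma\subset B\setminus U.
\end{equation}

Form the total complex of simplicial chains
$$
\cC:=\bigoplus_\sigma\Theta(V_\sigma)[\dim\sigma]
$$
on $\mathcal M_{1,1}$. Restriction to the origins of the abelian schemes maps it to the chains of $B$ with coefficients in $\cO$. So we get a map of coherent sheaves
$$
\operatorname{ev}\colon H^0(\cC)\longrightarrow H_0(B,\cO)=\cO.
$$

\begin{lem}\label{inj}
Projection to one top simplex identifies $H^0(\cC)$ with the subsheaf of monodromy invariants in $H^{2N}(\Theta(V))$.
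\end{lem}

\begin{proof}
Filter by $\dim\sigma$. The term $H^j(\Theta(V_\sigma))$ has total degree $j-\dim\sigma$. By \eqref{index} and \eqref{gap}, simplices outside $U$ contribute only in degrees $\ge2$. Simplices in $U$ contribute only for $j=2N$. So $H^0(\cC)$ is the kernel of the boundary map from simplices of dimension $2N$ to those of dimension $2N-1$. This kernel is the sheaf of flat sections.
\end{proof}

\subsection{The class of the period cycle}
Choose a smooth partition of unity $(w_x)$ on $B$ subordinate to the open stars of the vertices. For a simplex $\sigma=(x_0,\ldots,x_l)$ let
$$
w_\sigma:=l!\sum_i(-1)^iw_{x_i}\,dw_{x_0}\cdots\widehat{dw_{x_i}}\cdots dw_{x_l}
$$
be the Whitney form. It has compact support in the open star of $\sigma$. Its derivative is the signed sum of the $w_{\sigma'}$ over the simplices $\sigma'$ which have $\sigma$ as a facet. Choose also a compactly supported Thom form $\Psi$ on $F$.

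Over the star of $\sigma$, each $u\in V_\sigma$ gives a holomorphic section $u^{0,2}$ of $F$. Each point $(b,m)$ of $\Gamma^\circ_{\beta,n}$ over the star gives a functional $\lambda=(m,\,\cdot\,)\in\Hom(V_\sigma,\Z)$, which is locally constant. This decomposes $\Gamma_{\beta,n}$ over the star into pieces $\Gamma_{\beta,n,\lambda}$. For $l=\dim\sigma$ define
\begin{equation}\label{cochain}
c_\sigma(u_0,\ldots,u_l):=\sum_{n,\lambda}q^nz^\lambda\int_{\Gamma_{\beta,n,\lambda}\times\Delta^l}w_\sigma\wedge\Big(m^{0,2}-\textstyle\sum t_iu_i^{0,2}\Big)^*\Psi.
\end{equation}
We check that this is a cycle in $\cC\otimes K$.

\emph{Convergence.} Fix the $u_i$. The integrands are supported over a fixed compact subset of $F$ lying above the star. Since $\Gamma_{\beta,n}\to F$ is finite, each integral converges. By Lemma \ref{norm}, on this compact set we have $\|m\|^2\le2n+C$, and a basis of $V_\sigma$ has bounded Hodge norm. Hence $|\lambda|^2\le C'(2n+C)$ in every nonzero term. So \eqref{cochain} lies in $R_{V_\sigma}$.

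\emph{Equivariance.} Adding $u\in V_\sigma$ to $m$ translates $\Gamma_{\beta,n,\lambda}$ by $u^{0,2}$. It changes $(n,\lambda)$ to $\big(n-\lambda(u)-u^2/2,\ \lambda+(u,\,\cdot\,)\big)$. This is the action \eqref{action}, so $c_\sigma$ is a homogeneous group cochain.

\emph{Closedness.} Analytic cycles have no boundary. Apply Stokes' theorem to the integrand of \eqref{cochain} on $\Gamma_{\beta,n,\lambda}\times\Delta^{l+1}$. The faces of $\Delta^{l+1}$ give the group coboundary of $c_\sigma$. The form $dw_\sigma$ gives the signed sum of the restrictions of the $c_{\sigma'}$ to $V_\sigma$.

So, with signs depending only on $\dim\sigma$, the $c_\sigma$ define a class
$$
c_\beta\ \in\ H^0(\cC)\otimes K.
$$
Here we have used that the Tate curve is flat over $\mathcal M_{1,1}$.

\begin{proof}[Proof of Theorem \ref{mod}]
For a top simplex, $w_\sigma$ is a top form of integral 1 supported in $\sigma\subset U$. So $c_\sigma$ is an average of the cocycles \eqref{theta} for the maps $\varpi(m)=m^{0,2}$. Under Lemma \ref{inj}, therefore, $c_\beta$ becomes $\vartheta_{\mu(\beta)}$, up to a sign independent of $\beta$.

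In particular the modular form of Lemma \ref{classical} is monodromy invariant, since its $q$-expansion is. It therefore takes values in $H^0(\cC)$. Applying $\operatorname{ev}$ gives a weakly holomorphic modular form with the same transformation law. Its $q$-expansion is
$$
\operatorname{ev}(c_\beta)=\sum_{\text{vertices }x}c_x(0)\big|_{z=1}=\sum_nq^n\int_{\Gamma_{\beta,n}}\Psi=\Theta_\beta.
$$
It is holomorphic at the cusp by Lemma \ref{constant}.
\end{proof}

\begin{proof}[Proof of Theorems A, B and C]
Theorem \ref{abel} and \eqref{VWJ} give $Z_\beta=\kappa\,\eta^{-\epsilon}\Theta_\beta$. With Theorem \ref{mod} this is Theorem C. The right side does not involve the polarisation. It satisfies \eqref{law} with $k$ replaced by $w=\frac12(\rk V-\epsilon)$.

In case (H) we have $\rk V=e(X)-e(S)$ and $\int_XDA=r^2L\cdot(L-K_S)$, while $|\Lambda^\vee/\Lambda|=r^{b_2(S)}$. In case (F) we have $\rk V=e(X)-2-b_2(Y)$ and $\int_XDA=2\,\vd-2$. These give the stated weights and formulae.
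\end{proof}

\section{Consequences and calculations}

\noindent\textbf{Growth.}
The invariants obey a Cardy formula of the kind predicted in \cite{MSW}.

\begin{cor}
In case (F), fix $\beta$ and let $n\to\infty$ in $\Z-\frac12\mu(\beta)^2$. Then $\DT(\beta,n)$ is eventually positive, and
$$
\log\DT(\beta,n)\ \sim\ 2\pi\sqrt{\tfrac16\big(D^3+c_2(Y)D\big)\,n}.
$$
\end{cor}

\begin{proof}
We have $\epsilon>0$ because $b_1(X)=0$. By Lemma \ref{constant} the most polar term of $(Z_\beta)$ is $q^{-\epsilon/24}\int_Bc_N(F)$, and it occurs only for $\beta\in\Lambda$. The leading term in the circle method comes from applying \eqref{law} to this term. It is positive by \eqref{sign}.
\end{proof}

\noindent\textbf{Instantons and monopoles.}
In \cite{Th} modularity is used to predict the monopole branch ($\phi\ne0$) from the instanton branch ($\phi=0$). In the twisted theory we can prove a statement in the opposite direction.

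\begin{cor}
Let $r=2$ and suppose that $2L\cdot(L-K_S)>e(S)$. Then all the $\VW^L$ are determined by the finitely many with $\Delta<0$ and $\beta$ taken mod $2$. Only the monopole branch contributes to these.
\end{cor}

\begin{proof}
A form of weight $k$ for a unitary representation is determined by its coefficients with $n\le k/12$. Indeed, if these vanish then dividing by $\eta^{2k}$ gives a cusp form of weight zero. Here $k=\frac12e(S)+K_SL+2L^2$, so the hypothesis says that $k/12<L^2/4$. By \eqref{dict}, $n<L^2/4$ means $\Delta<0$. The Bogomolov inequality then excludes $\phi=0$.
\end{proof}

We finish with two checks by direct calculation. Both use the ideal sheaf $\cE$ of a point in a divisor $X$. By Serre duality its virtual tangent space is that of $\cO_X$ plus
\begin{equation}\label{point}
T_Y-\Lambda^2T_Y-\cO(X)+A(-X),
\end{equation}
evaluated at the point.\medskip

\noindent\textbf{Rank 2 on $\PP^2$.}
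Take $L=\cO(1)$. The spectral surfaces are quadrics, so $V=\langle-2\rangle$, $N=0$, $\epsilon=20$ and $\kappa=2^{-6}$. For $c_1=-1$, Theorem C gives
$$
\sum_{c_2}\VW^L_{2,-1,c_2}\,q^{c_2}=\frac{\sum_{a\in\Z}q^{a^2}}{64\prod_j(1-q^j)^{20}}=\frac{1+22q+270q^2+\cdots}{64}.
$$
For $c_2=1$ there are two fixed loci. The instanton $\Omega_{\PP^2}(1)$ is isolated, with six normal directions of weight 1. It contributes $1$.

The monopole locus is the $\PP^2$ of ideals of points in the doubled zero section. Let $x$ be its hyperplane class. By \eqref{point} its virtual cycle is $3x$, and it contributes
$$
\frac1{64}\int_{\PP^2}3x\cdot\frac{(1+5x+7x^2)\cdot2(1+x)}{(1+x)(2x-1)}=-\frac{42}{64}.
$$
The total is $22/64$, as predicted.\medskip

\noindent\textbf{Surfaces in $\PP^3$.}
In degree $d$ we have $\epsilon=d^3+6d$ and $N=\binom{d-1}3$. For $d=1,2,3$ the series $\Theta$ is $1$ or the theta series of $A_1$ or $E_6$ respectively.

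For $d=4$ the base $B$ is a Lefschetz pencil, with 108 nodal fibres. At each of them the vanishing cycles $\pm m$ form one branch of $\Gamma_{0,1}$, which meets the zero section once. So $\Theta_0=-1+108q+\cdots$, as in \cite{MP}. Theorem C then predicts $\DT(0,1)=108-88=20$.

The moduli space is the universal quartic in $\PP^3\times\PP^{34}$. The term $A(-X)$ in \eqref{point} cancels the obstruction $H^2(\cO_X)$, so the obstruction bundle has the class of $\Lambda^2T_{\PP^3}$. Therefore
$$
\DT(0,1)=\int_{\PP^3}c_3(\Lambda^2T_{\PP^3})=c_1c_2-c_3=24-4=20.
$$

\end{document}
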